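# Almost every orbit of a generic dissipative surface diffeomorphism converges to a hyperbolic attractor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for a $C^1$-generic area-contracting surface diffeomorphism, Lebesgue almost every point lies in the basin of a hyperbolic attractor. No assumption is made on the number of sinks. Consequently, in this class, time averages converge almost everywhere, physical measures describe almost every orbit, and the Milnor, statistical and minimal attractors coincide.

## 1. Introduction

Ilyashenko and Negut [IN] found open sets of systems in which a large part of the attractor is visited with frequency at most $2^{-n}$. Ilyashenko and Volk [IV] reached $2^{-n^k}$ for skew products. Can a part of the attractor of a generic system be visited with frequency *zero*?

This belongs to Ilyashenko's problem of whether the following three sets coincide generically (see [FHKO, Problem 1.1]).

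- The *Milnor attractor* $A_M$ is the smallest closed set containing almost every $\omega$-limit set.
- The *statistical attractor* $A_{stat}$ is the smallest closed set whose neighbourhoods are visited with frequency one by almost every orbit.
- The *minimal attractor* $A_{min}$ is the closure of the union of the supports of the Cesàro limit points of the iterates of Lebesgue measure.

Behind this lies the basic question of Palis's program: what does almost every orbit of a typical system do? We answer both questions for dissipative surface maps in the $C^1$ topology.

Let $M$ be a closed connected surface with a smooth area measure $m$, and let $U\subset M$ be a compact subsurface with smooth boundary. Put
$$\mathcal D=\{f\in\mathrm{Diff}^1(M):\ f(U)\subset\operatorname{int}U,\ \operatorname{Jac}f<1\text{ on }U\}.$$
A *hyperbolic attractor* is a transitive attracting hyperbolic set; periodic sinks are included. Let $W(f)$ be the set of points of $U$ that lie in the basin of a hyperbolic attractor.

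**Theorem A.** *For $f$ in a residual subset of $\mathcal D$, we have $m(U\setminus W(f))=0$.*

**Corollary B.** *For $f$ in a residual subset of $\mathcal D$, the restriction $f|_U$ has the following properties.*

1. *There are at most countably many physical measures. They are ergodic, their supports are the hyperbolic attractors, and their basins cover almost all of $U$.*
2. *$A_{min}=A_{stat}=A_M$. Almost every orbit visits every open set meeting its $\omega$-limit set with positive lower frequency.*
3. *The stable manifolds of periodic orbits are dense in $U$.*

**Previous results.** Araújo's theorem [Ar] gives the conclusion of Theorem A for generic surface diffeomorphisms *with finitely many sinks*; see [P2, §3.1] for its history. Potrie [P1] showed that generic Lyapunov stable dissipative homoclinic classes on surfaces are hyperbolic attractors. This left open whether a set of positive area could converge to aperiodic classes, or to classes that are not Lyapunov stable. Santiago [San] excluded generic physical measures on a saddle point under the assumption that the basin is dense.

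Coincidence of attractors was known for certain generic skew products with circle fibre [Ok] and for $C^0$-generic interval maps [FHKO]. Item 3 is the density statement associated with the asymptotic closing problem [C1, Question 4.12].

Theorem A is an almost-everywhere version of Smale's conjecture on the $C^1$-density of hyperbolicity on surfaces (see [C2]). The area-contracting case of that conjecture was announced in the preprint arXiv:1109.4884. To our knowledge that claim has not been confirmed, and we do not use it. We do not prove finiteness of attractors, and our proof needs both area contraction and the $C^1$ topology.

**Method.** Away from a hyperbolic set, small rotations can keep the derivative nearly conformal, and hence contracting. This idea goes back to Mañé and Bochi [Bo]. The difficulty is to close up a set of positive area, because the perturbations for different orbits interfere.

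We use the fact that typical points are wandering, so the earlier part of an orbit can be modified after its future has been designed. We concentrate the mass in finitely many tiny discs. A bootstrap (§§4, 6) makes these discs arbitrarily small compared with every scale of the perturbation, without increasing their number. They are then sent to sinks one at a time (§5). The hyperbolic set is treated in §7.

**Quoted results.** We use standard hyperbolic theory and the following properties of $C^1$-generic surface diffeomorphisms.

- **(G1)** They are Kupka–Smale. Chain classes containing periodic points are homoclinic classes. If arbitrarily fine pseudo-orbits lead from $x$ to $y$, then true orbits lead from any neighbourhood of $x$ to any neighbourhood of $y$ [BC].
- **(G2)** Transitive compact invariant sets with a dominated splitting are hyperbolic ([PS]; see [Sam] for the generic statement).
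- **(G3)** A Lyapunov stable homoclinic class containing a dissipative periodic point is a hyperbolic attractor [P1].

We also use Hayashi's connecting lemma [Ha]. It joins a forward and a backward orbit passing sufficiently near a non-periodic point $z$, by a $C^1$-small perturbation supported near a bounded number of iterates of $z$.

**Conventions.** A compact surface each of whose components has boundary carries a flat metric. By Moser's theorem, we may take a metric on $M$ that near $U$ is flat and has area $m$. We use affine notation at small scales. We write $A(f)=\bigcap_n f^n(U)$, and $[X]_r$ for the closed $r$-neighbourhood of $X$.

## 2. Flexible windows

Fix a small $\varepsilon>0$. We work in an open subset of $\mathcal D$ on which $\|Df^{\pm1}\|\le C_0$ and $e^\varepsilon\operatorname{Jac}f\le\sigma^2<1$ on $U$.

Consider a *window* $x_0,\dots,x_\ell$ of an orbit, or of a fine pseudo-orbit, in $U$. Orient the tangent spaces so that the maps $Df(x_t)$ preserve orientation. The image of a line under
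$$Df(x_{\ell-1})\,\mathrm{Rot}_\theta\cdots Df(x_0)\,\mathrm{Rot}_\theta$$
turns monotonically with $\theta$. The window is *flexible* if the image of every line turns by more than $\pi$ as $\theta$ runs through $[-\varepsilon,\varepsilon]$. This is an open condition, and it allows any line to be sent to any line.

**Lemma 1.** *For large $\ell$, the points of $A(f)$ whose orbits have no flexible window of length at most $\ell$ form a set with a dominated splitting.*

*Proof.* Take a non-flexible window of length $n$ and a line that turns by at most $\pi$. Let $I_t$ be the arc it sweeps in the projective line at time $t$. Then $I_{t+1}=Df([I_t]_\varepsilon)$. So for $0<t<n$ the length of $I_t$ is bounded below and is at most $\pi-2\varepsilon$.

Let $J_t$ be the complementary arc. The preimage of $J_{t+1}$ is $J_t$ shortened by $\varepsilon$ at both ends. Hence $Df^{-1}$ uniformly contracts the Hilbert metrics of these arcs, and the ratio of the singular values of $Df^n$ is exponentially large in $n$.

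By [BG, Theorem A], such uniform growth is equivalent to domination. So the set of orbits with no flexible window is dominated. Domination extends to nearby invariant sets. ∎

Choose $n(\ell)>\ell$ with $8C_0^\ell\sigma^{n(\ell)}\le1$. An orbit in $A(f)$ is *$\ell$-rigid* if it has no flexible window of length at most $\ell$, or if it is periodic of period at most $n(\ell)$. This is a closed condition on the map and the orbit.

**Standing hypothesis, until the end of §6.** The map $f$ is smooth, $H_0\supset M\setminus\operatorname{int}U$ is closed, and $G=M\setminus H_0$. For some $\ell$, the set $\overline G$ contains no $\ell$-rigid orbit.

By compactness there are $\ell_0$ and a small $\delta_0>0$ with two properties. Every $\delta_0$-pseudo-orbit in $G$ of length $\ell_0$ contains a flexible window of length at most $\ell$. Every periodic $\delta_0$-pseudo-orbit in $G$ has period $n>n(\ell)$, so that $\sigma^n\le1/8$.

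The letters $C,c$ denote large and small constants depending only on $f,H_0,\varepsilon$. A constant appearing in a definition or hypothesis is chosen to dominate those in the estimates that use it.

**Lemma 2.** *Normalize products to have determinant $\pm1$.*

*(a) There is $K$ such that along any $\delta_0$-pseudo-orbit in $G$ one can choose $|\theta_t|\le\varepsilon$ so that all products of consecutive maps $Df(x_t)\mathrm{Rot}_{\theta_t}$ have norm at most $K$.*

*(b) For a periodic pseudo-orbit of period $n$, one can choose the angles so that the product over one period has spectral radius at most $\sigma^{-n}/4$.*

*Proof.* (a) It suffices to bound the initial products. Suppose the product $P$ chosen so far has norm $p$. Reserve the next $\ell_0$ steps, and call their product $F$. Then use zero angles until the product $B$ of the subsequent steps first has norm $\beta\ge3C_0^{\ell_0}$.

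Choose $F$ to send the long image axis of $P$ to the direction most contracted by $B$. In singular bases, the entries of $BFP$ are bounded by $C_0^{\ell_0}$ times $0,\ \beta/p,\ p/\beta,\ 1/(p\beta)$. Thus $\|BFP\|\le p/3+C$, and we repeat. Incomplete blocks have bounded norm.

(b) Write the product cyclically as $BF$, where $F$ is a flexible window. Send the long image axis of $B$ to its most contracted direction. Then $|\operatorname{tr}BF|\le C_0^\ell$, so the spectral radius is at most $2C_0^\ell$. ∎

## 3. Perturbation tools

For $0\le\alpha\le\varepsilon$, let $\mathcal X_\alpha$ be the convex set of matrices with $\|X\|\le\varepsilon+\alpha$ and $|\operatorname{tr}X|\le\alpha$. A smooth diffeomorphism $g$ is *$\alpha$-admissible* if $g=f$ outside $U$ and, on $U$,
$$d(g,f)\le\alpha\delta_0,\qquad Dg(x)=Df(x)\exp X(x),\qquad X(x)\in\mathcal X_\alpha .$$
Such a map satisfies $\operatorname{Jac}g\le\sigma^2$ on $U$ and is $O(C_0\varepsilon)$-close to $f$ in $C^1$. It has *resolution* $s\le\delta_0$ if $\|D^2g\|\le1/s$.

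For a perturbation $g'=g\circ h$, its *support* is that of $h$, and its *size* is $\sup d(h(x),x)$. It *costs* $\tau$ if it increases $\alpha$ by at most $\tau$. Throughout, we assume that the stated costs keep $\alpha\le\varepsilon$. Any $h$ that is $c\tau$-close to the identity in $C^1$ costs $\tau$.

The next lemma is a form of Franks' lemma. It allows rotations by $\varepsilon$ to be repeated at nested scales at arbitrarily small cost.

**Lemma 3.** *Let $g$ be $\alpha$-admissible with resolution $s$. Suppose that $\gamma\le c\tau$, $\varrho\le\gamma s$, $B(x,2\varrho)\subset U$ and $|x'-g(x)|\le\gamma\varrho$. Let $X_\theta$, $0\le\theta\le1$, be a segment in $\mathcal X_\alpha$ starting at $X(x)$, and put $L_\theta=Df(x)\exp X_\theta$. Then there is a perturbation in $B(x,2\varrho)$, of cost $\tau$ and resolution $c\varrho e^{-1/\gamma}$, with*
$$g'(x+v)=x'+L_{\theta(|v|)}v+O(\gamma|v|)\qquad(|v|\le\gamma s).$$
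*Here $\theta(r)=\theta_0(\gamma\log(\varrho/r))$, where $\theta_0$ is a fixed smooth step from $0$ on $(-\infty,0]$ to $1$ on $[1,\infty)$. The error term vanishes for $|v|\le\varrho$.*

*Proof.* Define
$$g'(x+v)=x'+L_{\theta(|v|)}v+\theta_0(|v|/\varrho-1)\,\big(g(x+v)-x'-L_0v\big).$$
On the support its derivative is $L_{\theta(|v|)}+O(\gamma)$, and $X_\theta\in\mathcal X_\alpha$ for all $\theta$. The other assertions follow from the formula. ∎

**Lemma 4 (tubes).** *Let $\Lambda=\exp(C/\tau)$. Let $x_0,\dots,x_b$ be an orbit of an admissible $g$ of resolution $s$, and let $\varrho_{t+1}\ge\varrho_t(\operatorname{Jac}g(x_t))^{1/2}$. Suppose the balls $B(x_t,\Lambda\varrho_t)$, $t<b$, are disjoint, lie in $G$, and have radii at most $s$. Then there is a perturbation in these balls, of cost $\tau$ and resolution $\delta=c\min\varrho_t$, with the following properties.*

- *It keeps the orbit and the Jacobians along it.*
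- *It is affine on each $B(x_t,10K\varrho_t)$, and the normalized products of the linear parts have norm at most $K$.*
- *A $\delta$-pseudo-orbit starting in $B(x_a,4\varrho_a)$ stays within $5K\varrho_t$ of $x_t$ for $a\le t\le b$.*

*Proof.* Use Lemma 3 to replace $Dg(x_t)$ by $e^{\operatorname{tr}X(x_t)/2}Df(x_t)\mathrm{Rot}_{\theta_t}$, with the angles of Lemma 2(a). The jumps of a pseudo-orbit contribute at most $K\delta/(1-\sigma)$. ∎

We call this perturbation a *tube with radii $\varrho_t$*. Orbits approaching a saddle of short period need a different device, in the spirit of Gourmelon [Go].

**Lemma 5 (short returns).** *Let $g$ be admissible with resolution $s$, and let $\gamma\le\tau C^{-n}$. Suppose $P=Dg^n(p)$ has an eigenvalue of modulus greater than $1/2$. Let $w\neq0$ make an angle at most $\gamma$ with the other eigenline. Assume*
$$|g^np-p|\le\gamma^2|w|,\qquad |w|\le\gamma^2s,$$
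*and that the balls $B(g^ip,|w|/\gamma)$, $0\le i<n$, are disjoint and lie in $G$. Put $\delta=|w|\exp(-\gamma^{-2})$.*

*Then there is a perturbation of cost $2\tau$ and resolution $\delta$, supported in $\bigcup_{i<n}g^iB(p,|w|/2)$, with the following property. All $\delta$-pseudo-orbits from $B(p+w,\delta)$ stay in the balls above, and those with finitely many jumps converge to a hyperbolic sink.*

*Proof.* The points $p_i=g^ip$, with $p_n:=p$, form a periodic pseudo-orbit in $G$. Lemma 2(b) gives segments in $\mathcal X_\alpha$, starting at the $X(p_i)$, along which the product $P_\theta$ reaches spectral radius $1/2$. Stop the segments when this first happens.

The other eigenvalue of $P_\theta$ then always has modulus at most $2\sigma^{2n}\le1/32$. Its eigenline $e(\theta)$ is therefore $C^n$-Lipschitz in $\theta$.

Apply Lemma 3 at each $p_i$, with $x'=p_{i+1}$ and $\varrho=C^{-n}|w|$. The resulting map satisfies
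$$g_1^n(p+v)=p+P_{\theta(|v|)}v+O(C^n\gamma|v|)\qquad(|v|\le|w|).$$
Start with $v_0=w$. The vector $g_1^n(p+v_k)-p$ has a length $r\le|v_k|/10$, and makes an angle at most $C^n\gamma$ with $e(\theta(r))$. Move it to a vector $v_{k+1}\in e(\theta(r))$ of the same length, by a bump supported in $B(p+v_{k+1},r/4)$. These balls are disjoint, and the bumps cost $\tau$.

After at most $C/\gamma$ periods, $|v_k|\le C^{-n}\varrho e^{-1/\gamma}$. There the return map is linear, with spectral radius $1/2$. Until then, errors grow by at most $C^{Cn/\gamma}$, which the choice of $\delta$ absorbs. ∎

The next lemma is a contracting version of Pugh's perturbation boxes [Pu]. The *core* of a parallelogram is its concentric copy scaled by $1-10^{-4}$.

**Lemma 6 (funnels).** *Given $\tau,\eta>0$, there are $N$ and $\kappa>0$ with the following property. For each admissible $g$ of resolution $s$ and each $z\in g^N(U)$, there is a centred parallelogram $Q$ with $B(0,1)\subset Q\subset B(0,1/\kappa)$ for which the following holds.*

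*Let $T=z'+dQ\subset B(z,\kappa s)$, with the sets $g^{-i}T$, $0\le i\le N$, disjoint and in $U$. Let $o$ be in the core $T^\circ$. Then a perturbation $g'$ of cost $\tau$ and resolution $\kappa d$, supported in $\bigcup_{i=1}^Ng^{-i}T$, keeps the orbit $g^{-N}o,\dots,o$ and satisfies*
$$g'^N(g^{-N}T^\circ)\subset B(o,\eta d).$$

*Proof.* Rescale so that $T=Q$, and put $P_i=Dg^{-i}(z)$. We find diffeomorphisms $\varphi_i$ supported in $Q$ and fixing $o$, with uniform $C^2$ bounds, such that:

- the derivative of $P_i\varphi_iP_i^{-1}$ is $c\tau$-close to the identity;
- $\varphi_1\circ\dots\circ\varphi_N$ maps the core into $B(o,\eta)$.

For small $\kappa$, the maps $g^{-i}\varphi_ig^i$ then give the perturbation. We choose large constants $n_2,\beta,n_1,E,N$ in this order.

Suppose first that some $P_k$, $k\le N$, has singular value ratio at least $E$. Take orthonormal coordinates $(\xi,\zeta)$ with $\partial_\xi$ the direction most contracted by $P_k$. Let $Q=[-\beta,\beta]\times[-1,1]$. Let $\psi=\psi_0(\xi/\beta,\zeta)$ be a fixed cutoff equal to $1$ on a slightly enlarged core.

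For $i\le n_2$, let $e_i$ minimize $|P_ie_i|$ subject to $\zeta(e_i)=1$. Then $|P_ie_i|\,\|\zeta\circ P_i^{-1}\|=1$ and $|e_i|\le C^{n_2}$. Let $\varphi_i$ be the time-$c\tau$ map of the field
$$-\psi(w)\,\zeta(w-o)\,e_i .$$
The derivative of this field is $e_i\otimes(O(1)\zeta+O(1/\beta)\xi)$. After conjugation by $P_i$ it is $O(1)$, provided $\beta\gg C^{n_2}$. In coordinates centred at $o$, these $n_2$ maps compose on and near the core to
$$(\xi,\zeta)\mapsto(\xi+a\zeta,\ \eta'\zeta),\qquad |a|\le C^{n_2},\quad\eta'\le\eta/10 .$$

It remains to make $\xi+a\zeta$ small beforehand. The flow of $-\psi(w)\,(\xi+a\zeta)(w-o)\,\partial_\xi$ does this in time $\log(10\beta/\eta)$. In both phases, points of the core remain in $\{\psi=1\}$.

Split this flow into $n_1$ small steps, performed at the indices $k-n_1<i\le k$. At step $i$, replace $\partial_\xi$ by the unit vector most contracted by $P_i$. Conjugation then does not increase the norm of the derivative of the field. For large $E$ we have $k>n_1+n_2$, and these unit vectors are as close to $\partial_\xi$ as we wish. Let all the other $\varphi_i$ be the identity.

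If all singular value ratios are below $E$, take $Q=[-1,1]^2$ and split the flow of $-\psi(w)(w-o)$ into $N$ small steps. ∎

### Positions

A *position* $(g,s,u,H)$ consists of an admissible $g$ of resolution $s$, a closed set $H\supset H_0$, and a $1/s$-Lipschitz function $u:M\to[0,1]$ such that
$$u\circ g\ge u,\qquad d(g^{-n}x,x)\ge s\quad\text{whenever } n\ge1\text{ and }0<u(x)<1. \tag{1}$$
The set $H$ is a target, and $\{u=0\}$ is a protected past. A point $y$ is *fresh* if $u(y)=1$ and $u(g^{-1}y)=0$. Comparing $u$ at $g^{n-1}y$ and at $g^{-1}y$ gives
$$d(g^ny,y)\ge cs\qquad(n\ge1,\ y\text{ fresh}). \tag{2}$$

Two facts follow directly from the definitions. If $h$ is supported in $\{u\ge1/2\}$, then $\min(2u,1)$ satisfies (1) for $g\circ h$, and fresh points stay fresh. If $h$ is the identity on $\{u=0\}$, then $\{u>0\}$ is forward invariant under $g\circ h$.

A point is *won* for a map $g'$ if its forward orbit meets $[H]_s$ or converges to a hyperbolic sink. A set is *$\delta$-secured* if the same holds for every $\delta$-pseudo-orbit that starts in it and has finitely many jumps. Its *trace* $\Sigma$ is the closure of the set of points these pseudo-orbits visit before meeting $[H]_s$.

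**(P)** *If $h$ has size at most $c\delta$ and is the identity near $\Sigma$, then every point of $[\Sigma]_{c\delta}$ is won for $g'\circ h$.*

Indeed, the next iterate continues one of the pseudo-orbits above. From then on the orbit is a $g'$-orbit in $\Sigma$, until it meets $[H]_s$.

**Lemma 7.** *Given $\tau$ and $n_0$, there is $\kappa>0$ with the following property. Every position has a perturbation of cost $\tau$, size at most $cs$ and resolution $\kappa s$, supported in $\{u=1\}\setminus[H]_{s/4}$, after which the following holds. If*
$$u(x)=1,\qquad d(x,H)\ge s/2,\qquad 1\le n\le n_0,\qquad d(g^nx,x)\le\kappa s,$$
*then the eigenvalues of $Dg^n(x)$ are at distance at least $\kappa$ from the unit circle.*

*Proof.* We use induction on $n$ and the colouring argument familiar from Donaldson's quantitative transversality. Rescale so that $s=1$. Each property already obtained survives sufficiently small perturbations, with $\kappa$ halved.

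Suppose $d(g^ix,x)\le\delta$ for some $i<n$ and a small $\delta$. By induction and the inverse function theorem, $x$ is $O(\delta)$-close to a uniformly hyperbolic, uniformly isolated fixed point $q$ of $g^i$. Either $g^nq=q$, or $g^nq$ is uniformly far from $q$. In both cases the assertion for $n$ holds at $x$.

Cover the remaining points satisfying $d(g^nx,x)\le\delta$ by balls $B$ of a common radius much smaller than $\delta$, with bounded overlap. By (1), the doubled balls lie in $\{u=1\}$. Colour the balls with boundedly many colours, so that doubled balls of one colour are disjoint and their first $n-1$ iterates avoid all doubled balls of that colour.

The rescaled maps $g^n|_{2B}$ lie in a $C^1$-compact family. For each member of it, a small diffeomorphism supported in $2B$ makes all fixed points in $\overline B$ hyperbolic. By openness and compactness, finitely many such diffeomorphisms suffice, and the constants are uniform. Treat the colours in turn, with sufficiently rapidly decreasing perturbations. ∎

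## 4. One orbit for a finite time

Let $S$ be large and put $\tau=\tau(S)=(\log\log S)^{-2}$. For a fresh point $y$ of a position, set
$$x_t=g^ty,\qquad r_t=se^{-S}(\operatorname{Jac}g^t(y))^{1/2},\qquad r_*=r_0\exp(-S^{3/2}).$$
Let $b_*$ be the first $t$ with $r_t\le r_*$ or $d(x_t,H)\le s/2$. Then $b_*\le CS^{3/2}$. Put
$$Z(y)=\bigcup_{t\le b_*}B(x_t,e^{S/3}r_t).$$

**Proposition 8.** *For $S\ge S_0$, where $S_0$ is independent of the position, there is a perturbation of cost $2\tau$ and resolution $cr_*$, supported in the balls of $Z(y)$ with $t<b_*$, such that one of the following holds.*

*(a) $B(y,r_0)$ is $cr_*$-secured, with trace in $Z(y)$.*

*(b) We have $r_{b_*}\le r_*$ and $d(x_a,x_b)\ge e^{S/10}r_a$ for all $a<b\le b_*$. The perturbation is a tube along $x_0,\dots,x_{b_*}$ with radii $r_t$.*

*Proof.* Choose in turn $\Gamma=C\log\Lambda$, $n_0=\lceil C\Gamma^2\rceil$ and $\gamma=\tau C^{-n_0}$. Then $n_0=O((\log\log S)^4)$ and $1/\gamma=S^{o(1)}$. Define
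$$\Theta(n)=\begin{cases}\exp(S/4-n\sqrt S),&n\le n_0,\\ \exp(S/8-\Gamma\sqrt n),&n>n_0.\end{cases}$$
For $n\le b_*$ we have $e^{S/10}\le\Theta(n)\le e^{S/4}$. A *conflict* is a pair $a<b\le b_*$ with $d(x_a,x_b)\le\Theta(b-a)r_a$.

If there is no conflict, the tube with radii $r_t$ gives (a) or (b). Otherwise take a conflict with $b$ minimal, and write $n=b-a$ and $\Theta=\Theta(n)$.

**Case $n>n_0$.** Use the radii $\varrho_t=r_t$ for $t<a$, and $\varrho_t=\Theta r_t$ for $a\le t\le b$. We check that the balls $B(x_t,\Lambda\varrho_t)$ are disjoint for each pair $a'<b'<b$. This is clear when $b'<a$.

Suppose $a'<a\le b'$, and let $n'=b'-a'$. The distance between the centres exceeds $e^{S/8-\Gamma\sqrt{n'}}r_{a'}$. The first radius is negligible compared with this bound. The ratio of the second radius to the bound is at most
$$\Lambda e^{-\Gamma\sqrt n}\,e^{\Gamma\sqrt{n'}}\sigma^{n'}\le\Lambda e^{-\Gamma\sqrt{n_0}+C\Gamma^2}<1/2 .$$

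Suppose $a\le a'$ and that the balls meet, so $|x_{b'}-x_{a'}|\le2\Lambda\Theta r_{a'}$. Put $q=n-(b'-a')\ge1$. Since $(a',b')$ is not a conflict,
$$\Gamma(\sqrt n-\sqrt{n-q})<\log2\Lambda,$$
and so $q\le\sqrt n$. Iterating the pair $b-b'\le q$ times gives $|x_b-x_{a+q}|\le2C^q\Lambda\Theta r_a$. Hence $|x_{a+q}-x_a|\le3C^q\Lambda\Theta r_a$. But $(a,a+q)$ is not a conflict either, so
$$\Gamma(\sqrt n-n^{1/4})<\sqrt n\log C+\log3\Lambda .$$
This contradicts the choice of $\Gamma$.

So the tube exists. It carries pseudo-orbits from $B(y,r_0)$ into $B(x_a,4\Theta r_a)$. Since $5K\sigma^n\le1$, it returns that ball into $B(x_a,2\Theta r_a)$ by an affine contraction, and the inclusion persists for pseudo-orbits. This gives (a).

**Case $n\le n_0$.** Put $p=x_a$, $p_i=g^ip$, $R=\Theta r_a$ and $P=Dg^n(p)$. The $p_i$ form a periodic pseudo-orbit in $G$, so $\sigma^n\le1/8$. Choose in turn
$$j_0=\lceil C\log(1/\gamma)\rceil,\qquad R_1=C^{j_0n}R,\qquad j_1=\lceil Cj_0\rceil .$$
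Note that $j_1n=S^{o(1)}$. By (2), $cs\le d(x_n,x_0)\le C^aR$. Thus $a\ge cS$, and $a':=a-j_1n$ is positive.

The balls $B(p_i,R_1)$, $i<n$, are disjoint, because $\Theta(n-1)=e^{\sqrt S}\Theta$. They also miss $B(x_t,\Lambda r_t)$ for $t<a'$. Otherwise, since $\Theta r_t\ge\sigma^{-j_1n}R$, we would get the earlier conflict
$$|x_{t+n}-x_t|\le C^n(\Lambda r_t+R_1)\le\Theta r_t .$$

Install a tube with radii $r_t$ along $x_0,\dots,x_{a'}$. The points $x_{a'},\dots,x_a$ are far from its support, as there is no earlier conflict. Between times $a'$ and $a$, the $cr_*$-pseudo-orbits from $B(y,r_0)$ therefore follow the orbit within
$$r_a\exp(S^{o(1)})\le Re^{-S/20}. \tag{3}$$

Suppose $P$ has spectral radius at most $1/2$. Then $\|P^k\|\le C^n(2/3)^k$. In an adapted norm, $g^n$ contracts a ball of radius $C^nR$ about $p$ into itself. The pseudo-orbits remain in the balls $B(p_i,R_1)$, and (a) holds.

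Otherwise put $w_j=x_{a-jn}-p$. For $1\le j\le j_1$,
$$w_{j-1}=Pw_j+O(R),\qquad w_0=0 .$$
So the component of $w_j$ along the eigenline of the larger eigenvalue is at most $C^n2^jR$. On the other hand, the absence of earlier conflicts gives
$$|w_j-w_{j-1}|>\Theta r_{a-jn}\ge8^jR,$$
and hence $|w_j|\ge C^{-n}8^jR$.

It follows that for $j_0\le j\le j_1$, the vector $w_j$ makes an angle at most $\gamma$ with the other eigenline, $R\le\gamma^2|w_j|$, and $|w_{j-1}|\le|w_j|/2$. Apply Lemma 5 with $w=w_{j_0}$. Its balls lie in the $B(p_i,R_1)$. The orbit before time $a-j_0n$ misses its support, with a margin of $C^{-n}|w|$. By (3), our pseudo-orbits enter $B(p+w,\delta)$. This gives (a). ∎

## 5. One orbit for all time

**Proposition 9.** *For each $\tau>0$ there is $\kappa>0$ with the following property. For any position and any fresh point $y$, there is a perturbation for which $B(y,\kappa s)$ is $\kappa s$-secured. It has cost $3\tau$, size at most $s/4$ and resolution $\kappa s$, and it is supported in $\{u\ge1/2\}\setminus H$.*

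*Proof.* All constants below depend on $\tau$, but not on the position. Put $\eta=1/(10\Lambda)$, and let $N,\kappa_1$ come from Lemma 6. Choose $n_0$ large. Apply Lemma 7, and keep the name $g$. Let $R$ be a very small constant multiple of $s$, chosen last.

Call a periodic orbit *short* if its period is at most $n_0$ and it is uniformly hyperbolic, with the constant furnished by Lemma 7 suitably reduced. By the inverse function theorem, there is a large constant $C_1$, independent of $R$, with the following property. If $u(x)=1$, $d(x,H)\ge s/2$, and $x$ is more than $C_1R$ away from all short orbits, then
$$d(g^nx,x)>C^NR/\kappa_1\qquad(1\le n\le n_0). \tag{4}$$

Put $x_t=g^ty$. Let $b$ be the first time at which one of the following occurs:

1. $d(x_b,H)\le s/2$;
2. $x_b$ is within $C_1R$ of a short orbit;
3. $d(x_b,x_a)\le R$ for some $a<b$.

The points $x_0,\dots,x_{b-1}$ are $R$-separated and satisfy (4). By (2), if the orbit ever returns within $O(R)$ of $x_t$, then $t\ge c\log(s/R)-O(1)$. We may therefore assume that all such $t$ are as large as we need.

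**Case 1.** A tube of constant radius $\eta R$ suffices.

**Case 2.** Backward iterates of $x_b$ approach the local stable set of the short orbit exponentially. So for a large constant $j$, the point $x_{b-j}$ is within $c\tau R$ of a set $V$. Here $V$ consists of the forward iterates of the local stable manifolds of radius $C^jC_1R$ of that orbit; these are discs if the orbit is a sink.

Let $t<b$ be the first time with $d(x_t,V)\le c\tau R$. A bump in $B(x_t,R/3)$ moves $x_t$ to a point $x'\in V$. This point is at least $(C_1-1)R$ away from the periodic orbit. Since $C_1$ is large, its later iterates avoid $B(x_t,R)$.

Install a tube along $x_0,\dots,x_t$, with radius a small constant multiple of $R$. Its support avoids the bump and $[V]_{c\tau R/2}$. If the short orbit is a sink, we are done.

If it is a saddle, also apply Lemma 5 at a point $p$ of the orbit. Take for $p+w$ an iterate of $x'$ with $|w|$ comparable to a small constant multiple of $R$. This iterate is reached in bounded time, and earlier iterates miss the new support. Decreasing the radius of the tube completes this case.

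**Case 3.** Let $Q$ be given by Lemma 6 at $x_b$, and let $\|\cdot\|$ be the norm with unit ball $Q$. Consider only the points $x_0,\dots,x_b$.

Start with $z'=x_b$ and $d=R$. As long as $d\ge\kappa_1R/100$ and two points of $z'+4dQ$ are at $\|\cdot\|$-distance at most $d/2$, take one of them as the new centre and halve $d$. At the end, $z'+dQ$ contains at least two points, and $z'+4dQ$ contains at most $17^2$. We can therefore multiply $d$ by a factor in $[2,3]$ so that no point satisfies
$$1-2\cdot10^{-4}\le\|x_t-z'\|/d\le1+10^{-4}.$$

Let $a'<b'$ be the first two indices with points in $T=z'+dQ$. We have $a'>N$, and $b'-a'>n_0$ by (4). Also by (4), the sets $g^{-i}T$, $0\le i\le N$, are disjoint. Install the funnel with $o=x_{a'}$.

Put $\rho=C^{-N}\kappa_1R/\Lambda$. Install two tubes:

- one along $x_0,\dots,x_{a'-N}$, with radius $\rho$;
- one along $x_{a'},\dots,x_{b'-N}$, with radii $\max(\rho,\eta R\sigma^{t-a'})$.

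Their balls are disjoint by $R$-separation. The balls of radius $\Lambda\rho$ miss the funnel, by the choice of $d,a',b'$. The larger balls occur only for $t-a'\le C\log(R/\rho)\le n_0-N$, and they miss the funnel by (4).

Each tube delivers its points into $g^{-N}T^\circ$, and the funnel sends them into $B(x_{a'},3\eta R)$. The return map of $B(x_{a'},4\eta R)$ has derivative of norm at most $C^NK\sigma^{n_0-N}<1/2$. Small jumps are absorbed by Lemma 4 and by the margin $\eta R$. So a ball about $y$ is secured, with uniform constants.

In all three cases, the supports chosen after Lemma 7 lie within $O(R)$ of points $x_t$ with $t<b$. They therefore lie in $\{u\ge1/2\}\setminus H$. ∎

## 6. Many orbits

Put $\bar\tau(S)=3\sum_{k\ge0}\tau(S^{(5/4)^k})$. The series converges, and $\bar\tau(S)\to0$ as $S\to\infty$.

**Proposition 10.** *Let $S\ge S_0$, with $S_0$ large. In a position, let $B_1,\dots,B_J$ be disjoint discs of radius $s$ consisting of fresh points. Give them non-negative weights of total at most $1$.*

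*Then there are points $y_j\in B_j$ and a perturbation $g\circ h$, of cost $\bar\tau(S)+\varepsilon/4$ and size at most $s$, with the following properties. The map $h$ is the identity on $\{u=0\}$ and near $H$. Except for indices of total weight at most $\bar\tau(S)$, every point of $B(y_j,se^{-S})$ is won.*

The essential point is that $S_0$ does not depend on $J$.

*Proof.* **The statement holds when $S$ is large in terms of $J$.** Apply Proposition 9 to the centres of the discs in turn, with $3\tau=\varepsilon/(4J)$. After each application, replace $(s,u,H)$ by $(c\kappa s,\ \min(2u,1),\ H\cup\Sigma)$, where $\Sigma$ is the new trace. By (P), the balls of radius $(c\kappa)^Js$ about all the centres are won for the final map.

It now suffices to deduce the statement for $S$ from the statement for $S'=S^{5/4}$, without increasing the number of discs.

**Choice of centres.** Choose the $y_j$ independently and uniformly in the concentric discs of radius $s/2$. Write $x^j_t,r^j_t$ for the data of §4, up to their stopping times. Discard $j$ if
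$$d(x^j_t,x^i_{t'})\le2e^{S/3}r^i_{t'}$$
for some $i\ne j$ and some $t,t'$. The sets $Z(y_j)$ of the remaining indices are disjoint.

To estimate the loss, fix a point $z$ and a time $t'$. Consider the points $y\in\bigcup_iB_i$ with
$$d(g^{t'}y,z)\le2e^{S/3}r_{t'}(y)\quad\text{and}\quad\operatorname{Jac}g^{t'}(y)\in[\lambda,2\lambda].$$
Their image lies in a disc of area $Cs^2e^{-4S/3}\lambda$. So they have area at most $Cs^2e^{-4S/3}$.

There are $O(S^{3/2})$ choices for each of $t$, $t'$ and the dyadic number $\lambda$. Conditioning on $y_j$, we see that $j$ is discarded with probability at most $CS^{9/2}e^{-4S/3}\le\tau(S)$. Fix a choice that discards weight at most $\tau(S)$.

**The next position.** Apply Proposition 8 to all remaining indices, obtaining $g_1$. Call $j$ *live* if alternative (b) holds. For a live index, consider the ellipses
$$E_t=g_1^tB(y_j,4r_0),\qquad 0\le t\le b_*.$$
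These ellipses, for all live indices, are disjoint and have bounded eccentricity.

On each $E_t$ with $t<b_*$, let $\tilde u$ vanish on the concentric ellipse $\frac12E_t$ and increase linearly along rays to $1$ on $\partial E_t$. Put $\tilde u=1$ elsewhere. Set
$$s'=cr_*,\qquad u'=\min(2u,1,\tilde u),\qquad B_j'=B(x^j_{b_*},s').$$
Let $H'$ be the union of $H$ and the traces of the secured indices.

Then $(g_1,s',u',H')$ is a position. The Lipschitz bound holds because the ellipses have inradius at least $4s'$. Monotonicity holds because $g_1$ maps $E_t$ affinely onto $E_{t+1}$, and $u=0$ on $g_1^{-1}E_0$. For the separation in (1), backward iterates of a point of $E_t$ lie first in earlier ellipses and then in $\{u=0\}$. The discs $B_j'$ are disjoint and consist of fresh points.

Apply the statement for $S'$ to the live discs $B'_j$. We obtain a map $g_2$ and points $y_j'\in B_j'$. By (P), points won in the new position are also won in the old one, and the secured balls are won for $g_2$.

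**Steering.** On the ellipses $\frac12E_t$, $t<b_*$, we still have $g_2=g_1$. Let $o_t\in\frac14E_t$ be the point of the backward orbit of $y_j'$. Compose $g_2$ with a diffeomorphism supported in the interior of $\frac12E_t$ that acts on $\frac14E_t$ as the homothety of centre $o_t$ and ratio $e^{-c\tau(S)}$. Together these cost $\tau(S)$.

Since $b_*\ge cS^{3/2}$, the ball $B(y_j,r_0)=\frac14E_0$ now arrives within
$$Cs'\exp(-c\,\tau(S)S^{3/2})\le s'e^{-S'}$$
of $y_j'$.

The steering is supported in the interior of $\{u'=0\}$, while $\{u'>0\}$ is forward invariant under $g_2$. So it changes neither the future of these arrivals nor that of the secured balls. The additional cost is $3\tau(S)$, and the total size is at most $s$. ∎

**Theorem 11 (capture).** *Under the standing hypothesis, let $\Delta\subset\operatorname{int}U\setminus f(U)$ be a closed disc and let $Y\subset\Delta$ have positive area. There is $N$ such that for every $\delta>0$ there is an $\varepsilon$-admissible $g$ with the following properties:*

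- *$d_{C^0}(g,f)<\delta$, and $g=f$ on $H_0\cap f^N(U)$;*
- *for at least $4/5$ of the area of $Y$, the $g$-orbit meets $[H_0]_\delta$ or converges to a hyperbolic sink.*

*Proof.* Fix $S\ge S_0$ with $\bar\tau(S)\le\varepsilon/4\le1/10$. Let $N$ come from Lemma 6 with $\tau=\varepsilon$ and $\eta=e^{-S}/2$. Let $u_0:M\to[0,1]$ be smooth, supported in $\operatorname{int}U$, and equal to $1$ near $\Delta\cup f(U)$. For small $s$, the data $(f,s,u_0\circ f^{-N},H_0)$ form a position, and the points of $f^N\Delta$ are fresh.

Partition $f^N\Delta$, up to a null set, into finitely many open patches, each small enough for one parallelogram $Q$ from Lemma 6. In each patch take a lattice tiling by translates of $2sQ$, and keep the tiles contained in the patch. By averaging over translations of the lattices, we may assume for small $s$ that the cores carry $9/10$ of the mass of $f^N_*(m|_Y)$.

Apply Proposition 10 to the discs of radius $s$ at the centres of the tiles, weighted by the normalized masses of the cores. Then install in each tile the funnel with $o=y_j$. The funnels are supported in $\bigcup_{t<N}f^t\Delta$. This set has not been perturbed, and the later orbits do not return to it. Taking $s$ small gives the theorem. ∎

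## 7. Proof of Theorem A

Compact subsets of $W(f)$ remain in $W(g)$ for $g$ near $f$. Hence $m(W(\cdot))$ is lower semicontinuous, and a generic $f$ is a point of continuity. For such $f$,
$$m(W(g)\setminus W(f))\to0\quad\text{as }g\to f. \tag{5}$$

For a given branch of a saddle, meeting $W$ and leaving $U$ are open properties of the orbit of that branch. So for generic $f$, each holds as soon as it can be achieved by arbitrarily small perturbations.

Fix a generic $f$, and put $\Omega=A(f)\setminus W(f)$. This set is compact and invariant. Given a small $\varepsilon$, take $\ell$ as in Lemma 1, and let $\mathcal R$ be the set of $\ell$-rigid points of $\Omega$.

By (G2), each ergodic measure on the dominated part of $\mathcal R$ has hyperbolic support. This support is neither a sink nor a source, so the measure has one positive and one negative exponent. By the usual compactness argument for invariant measures, the dominated part is uniformly hyperbolic. The rest of $\mathcal R$ consists of finitely many saddles. Thus $\mathcal R$ is hyperbolic of saddle type.

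**Lemma 12.** *No stable or unstable branch of a saddle is contained in $\Omega$.*

*Proof.* Suppose an unstable branch lies in $\Omega$, and take a non-periodic point $z$ on it. By Conley's theory, arbitrarily fine pseudo-orbits lead from $z$ to a quasi-attractor $\mathcal Q$, that is, a chain class with arbitrarily small trapping neighbourhoods.

By (G1) and (G3), $\mathcal Q$ is either a hyperbolic attractor or has no periodic points. In both cases it misses the saddle and the orbit of $z$. By (G1) and Hayashi's lemma, an arbitrarily small perturbation makes the orbit of the branch enter the interior of a small compact trapping neighbourhood $V$ of $\mathcal Q$, without changing the map on $V$. If $\mathcal Q$ is a hyperbolic attractor, this contradicts genericity.

Suppose $\mathcal Q$ has no periodic points. Then it misses $\mathcal R$, by shadowing. So we may take $V$ free of $\ell$-rigid orbits. Approximate by a smooth map that retains these properties.

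Let $y$ be the first point in $V$ of an orbit on the branch. Take an open trapping region $V'\supset V$ so close to $V$ that it misses the past of $y$ and its closure is mapped into $\operatorname{int}V$. Apply Proposition 9 with $H=H_0=M\setminus V'$, with $u=1$ on $V$ and $u=0$ outside $V'$, and with $s$ small. The orbit of $y$ stays in $V$, so it converges to a sink, and its past is unchanged. Since $\varepsilon$ is arbitrary, this again contradicts genericity.

For a stable branch, apply the connecting step to $f^{-1}$. A quasi-attractor of $f^{-1}$ meeting $U$ would lie in $A(f)$ and have a neighbourhood $V\subset U$ with $V\subset f(V)$. This is impossible, as $f$ contracts area. So the orbit of the branch can be made to leave $U$, a contradiction. ∎

**Lemma 13.** *Every point of $\mathcal R$ is a connected component of $\Omega$.*

*Proof.* Otherwise there are arbitrarily small non-trivial continua in $\Omega$ through some $y\in\mathcal R$. By expansivity, each leaves a fixed small neighbourhood of the orbit of $y$ at some time. Take such a time of least modulus, and pass to a Hausdorff limit. This gives an arc of $\Omega$ issuing from some $y'\in\mathcal R$ and lying in its local unstable or stable manifold. We treat the unstable case; the other is symmetric.

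All large iterates of $y'$ carry one-sided unstable arcs in $\Omega$ of a fixed length. If $y'$ is asymptotic to a periodic orbit, then $\Omega$ contains a branch, contrary to Lemma 12.

Otherwise the iterates of $y'$ lie on distinct stable leaves. Choose two very close iterates whose arcs point to the same side. One of these arcs crosses the local stable leaf of the other point. Iterating it shows that $\Omega$ contains the full local unstable manifold of a recurrent point of $\mathcal R$. By shadowing, that manifold crosses the stable manifold of a saddle. By the inclination lemma, $\Omega$ contains the unstable manifold of this saddle, again contrary to Lemma 12. ∎

Suppose now that $m(U\setminus W(f))>0$. Since $m(A(f))=0$, there is a closed disc $\Delta\subset\operatorname{int}U\setminus f(U)$ such that $Y=\Delta\setminus W(f)$ has positive area. We fix $Y$. For every small $\varepsilon$ we construct a map $O(\varepsilon)$-close to $f$ for which $W$ contains a fifth of $Y$. This contradicts (5).

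**Step 1: a cutoff that surviving orbits do not see.** By Lemma 13, $\mathcal R$ is covered by finitely many disjoint small sets that are open and closed in $\Omega$. So there is a smooth $\chi:M\to[0,1]$ that equals $1$ near $\mathcal R$, takes only the values $0$ and $1$ near $\Omega$, and is supported in finitely many small disjoint open *pieces*.

Give each piece affine coordinates $(\xi,\zeta)$ adapted to the hyperbolic splitting, with $\xi$ ranging in an interval of length at most $1/4$. For transitions between pieces, $Df$ is then close to a diagonal matrix that expands $\xi$ and contracts $\zeta$.

Choose an open set $O$ with $f(\overline O)\subset O$, whose closure lies in the basin of finitely many hyperbolic attractors. It can be taken to contain any given compact subset of $W(f)$. So we may assume that $\chi\in\{0,1\}$ near $A(f)\setminus O$, and that
$$\text{every }\ell\text{-rigid orbit in }U\setminus O\text{ lies in }\operatorname{int}\{\chi=1\}. \tag{6}$$

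Modify $\chi$ inside $O$ so that it vanishes near those attractors. Then multiply it by $u_0\circ f^{-n_1}$, with $u_0$ as in Theorem 11 and $n_1$ large. Now $\chi=0$ near $M\setminus f(U)$, and
$$\chi\in\{0,1\}\ \text{ near }\ \big(\Delta\cup\dots\cup f^{n_1}\Delta\cup f^{n_1+1}U\big)\setminus O. \tag{7}$$
Thus $\chi$ is locally constant, with a uniform margin, along every sufficiently fine pseudo-orbit from $\Delta$ that avoids $O$.

All these properties are open. Replace $f$ by a close smooth approximation, still denoted $f$, and keep the set $Y$.

**Step 2: a push along the unstable direction.** Let $\phi:[0,1]\to[0,1]$ be smooth, with $\phi=0$ on $[0,0.6]$ and $\phi(1)=1$. For large $n$ define
$$\omega(z)=\phi\big(1-\chi(f^{-1}z)\big)\prod_{i=0}^n\phi\big(\chi(f^iz)\big),\qquad F=\frac{\omega}{\partial_\xi(\xi\circ f^n)}\,\partial_\xi .$$
The sets $f^t(\operatorname{supp}\omega)$, $0\le t\le n$, are disjoint.

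We claim that for each fixed $k$ and all large $n$, the fields $f^t_*F$, $t<k$, have derivatives bounded by a constant $C$ independent of $k$. Write
$$f^t_*F=(\omega\circ f^{-t})\,e_t/\lambda_t,\qquad d\xi(e_t)=1,\qquad \lambda_t=d(\xi\circ f^{n-t})(e_t).$$
The slopes of the iterates of $e_t$ obey a uniformly contracting recursion. Hence the derivative of the $i$-th slope is at most $C_k\mu^i+C\|Df^i\|$, for some $\mu<1$. Summing along the orbit gives
$$\|D\log|\lambda_t|\|+\|D(\omega\circ f^{-t})\|\le C_k+C\sum_{i\le n-t}\|Df^i\|\le C_k+C|\lambda_t| .$$
Thus $\|D(f^t_*F)\|\le C+C_k/|\lambda_t|$. Since $|\lambda_t|\to\infty$ as $n\to\infty$, the claim follows.

Take $k=\lceil C/\varepsilon\rceil$, and then $n$ large. For $\theta\in[0,1]$, let $h_\theta$ be the time-$\theta/k$ map of $\sum_{t<k}f^t_*F$. It is $\varepsilon$-close to the identity in $C^1$, and as close as we wish in $C^0$. If $\Phi^\theta$ is the flow of $F$, then
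$$(f\circ h_\theta)^t(z)=f^t(\Phi^\theta z)\qquad(z\in\operatorname{supp}\omega,\ k\le t\le n). \tag{8}$$

Along the flow, $\xi\circ f^n$ has derivative $\omega$. Hence $\int_0^1\omega(\Phi^\theta z)\,d\theta\le1/4$. Also, zeros of $\omega$ are fixed by the flow. So whenever $\omega(z)=1$,
$$0<\omega(\Phi^\theta z)\le1/2\quad\text{for at least half of all }\theta\in[0,1]. \tag{9}$$

**Step 3: capture.** Put
$$H_1=\{x:\chi(f^ix)\ge1/2\text{ for }0\le i\le n\},\qquad H_0=\overline O\cup H_1\cup(M\setminus\operatorname{int}U).$$
By (6), the standing hypothesis holds. Let $g$ be given by Theorem 11, with $\delta$ very small.

Both $g$ and $g\circ h_\theta$ are $C^0$-close to $f$ and equal to $f$ near the attractors in $O$. So for either map, orbits that enter $O$ converge to hyperbolic attractors.

If $W(g)$ contains $2/5$ of $Y$, we are done. Otherwise there is $Y'\subset Y$, of area at least $\frac25m(Y)$, whose $g$-orbits avoid $O$ and meet $[H_1]_\delta$.

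By (7), the values of $\chi$ along such an orbit form a sequence of zeros and ones. It starts with a zero and contains a run of at least $n+1$ ones. Let $z$ be the point at the start of the first such run. Then $\omega(z)=1$. The orbit does not meet the support of $h_\theta$ earlier, since by (7) that would produce an earlier run. So the $(g\circ h_\theta)$-orbit also reaches $z$.

By (8), from one step before $z$ until $n$ steps after it, this orbit is uniformly close to the $f$-orbit of $\Phi^\theta z$. If it never entered $O$, then (7) would force $\omega(\Phi^\theta z)\in\{0,1\}$. By (9), it therefore enters $O$ for at least half of all $\theta$.

By Fubini's theorem, there is a $\theta$ for which $W(g\circ h_\theta)$ contains half of $Y'$, and so a fifth of $Y$. This contradicts (5) and proves Theorem A. ∎

## 8. Proof of Corollary B

For generic $f$, each hyperbolic attractor carries an ergodic, fully supported measure whose basin contains almost every point of the topological basin. This is essentially Qiu's theorem [Q], and we recall the argument. It is immediate for sinks.

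For a non-trivial attractor, let $\mathcal E(f)$ be the set of its invariant measures that satisfy Pesin's entropy formula. By [CCE] and Ruelle's inequality, for almost every point of the basin all limits of empirical measures belong to $\mathcal E(f)$. By structural stability and upper semicontinuity of entropy, $\mathcal E(f)$ depends upper semicontinuously on $f$. For $C^2$ maps it consists of the single, fully supported SRB measure. Hence it is generically a single fully supported measure, which is then ergodic.

There are at most countably many hyperbolic attractors $A_i$, since their basins are open and disjoint. Let $\mu_i$ be their measures. By Theorem A, almost every $x\in U$ has empirical measures converging to some $\mu_i$, with $\omega(x)=A_i=\operatorname{supp}\mu_i$. This gives item 1 and the statement on frequencies.

The Cesàro averages of $f^n_*(m|_U)$ converge to $\sum_ic_i\mu_i$, with every $c_i>0$. Therefore
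$$A_{min}=A_{stat}=A_M=\overline{\textstyle\bigcup_iA_i},$$
which proves item 2.

Finally, $W(f)$ has full area, so it is dense in $U$. The stable manifolds of periodic orbits are dense in the basin of each hyperbolic attractor. This proves item 3. ∎

## References

- [Ar] A. Araújo, *Existência de atratores hiperbólicos para difeomorfismos de superfícies*, thesis, IMPA, 1988.
- [BC] C. Bonatti, S. Crovisier, Récurrence et généricité, *Invent. Math.* 158 (2004).
- [BG] J. Bochi, N. Gourmelon, Some characterizations of domination, *Math. Z.* 263 (2009).
- [Bo] J. Bochi, Genericity of zero Lyapunov exponents, *Ergodic Theory Dynam. Systems* 22 (2002).
- [C1] S. Crovisier, Perturbation de la dynamique de difféomorphismes en topologie $C^1$, arXiv:0912.2896.
- [C2] S. Crovisier, Dynamics of $C^1$-diffeomorphisms: global description and prospects for classification, arXiv:1405.0305.
- [CCE] E. Catsigeras, M. Cerminara, H. Enrich, The Pesin entropy formula for $C^1$ diffeomorphisms with dominated splitting, *Ergodic Theory Dynam. Systems* 35 (2015).
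- [FHKO] M. Foryś-Krawiec, J. Hantáková, M. Kowalewski, P. Oprocha, Observable dynamics and the generic coincidence of Milnor, statistical, and physical attractors, arXiv:2511.09718.
- [Go] N. Gourmelon, A Franks' lemma that preserves invariant manifolds, *Ergodic Theory Dynam. Systems* 36 (2016).
- [Ha] S. Hayashi, Connecting invariant manifolds and the solution of the $C^1$ stability and $\Omega$-stability conjectures for flows, *Ann. of Math.* 145 (1997).
- [IN] Yu. Ilyashenko, A. Negut, Invisible parts of attractors, arXiv:0901.0316.
- [IV] Yu. Ilyashenko, D. Volk, Cascades of $\varepsilon$-invisibility, arXiv:0906.3567.
- [Ok] A. Okunev, Milnor attractors of skew products with the fiber a circle, arXiv:1508.02132.
- [P1] R. Potrie, Generic bi-Lyapunov stable homoclinic classes, arXiv:0903.4090.
- [P2] R. Potrie, Partial hyperbolicity and attracting regions in 3-dimensional manifolds, arXiv:1207.1822.
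- [PS] E. Pujals, M. Sambarino, Homoclinic tangencies and hyperbolicity for surface diffeomorphisms, *Ann. of Math.* 151 (2000).
- [Pu] C. Pugh, The closing lemma, *Amer. J. Math.* 89 (1967).
- [Q] H. Qiu, Existence and uniqueness of SRB measure on $C^1$ generic hyperbolic attractors, *Comm. Math. Phys.* 302 (2011).
- [Sam] M. Sambarino, A (short) survey on dominated splitting, arXiv:1403.6050.
- [San] B. Santiago, Dirac physical measures for generic diffeomorphisms, arXiv:1609.03766.
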